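\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,hmarginratio=1:1]{geometry}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Telescopic Hovey--Strickland Question}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\newcommand{\dual}{\mathrm{dual}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
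\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\thick}[1]{\langle #1\rangle}

\title{On the telescopic analogue of the Hovey--Strickland conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the analogue of the Hovey--Strickland conjecture for $T(n)$-local spectra fails at every height $n\ge 2$ and every prime. The Balmer spectrum of the dualizable $K(n)$-local spectra is now known to have $n+1$ points. We prove that the Balmer spectrum of the dualizable $T(n)$-local spectra has $2^{2^{\aleph_0}}$ points, and that $K(n)$-localization does not detect tensor-nilpotence of maps between such spectra. The new thick ideals are distinguished by a growth rate attached to the Euler classes of the cyclotomic tower. We bound this rate from below for the sphere by means of norms, and we construct dualizable spectra of arbitrarily small rate by an infinite cancellation of cells.
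\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By the theorem of Hopkins and Smith \cite{HS98}, a single integer decides which finite $p$-local spectra can be built from which. Hovey and Strickland \cite{HS99} conjectured that this remains true for dualizable $K(n)$-local spectra: every non-zero thick tensor-ideal of $\Sp_{K(n)}^{\dual}$ should be one of the ideals $\mathcal D_k$ generated by a finite spectrum of type $k\le n$. Barthel, Heard, and Naumann \cite{BHN} reduced the conjecture to a problem of Chai on Lubin--Tate space and solved it at height two. It has recently been proved at all heights by Ma \cite{Ma}, who also reports an independent proof by Li; see \cite{OAI} as well.

The work \cite{BHN} is part of a larger program, which asks for the Balmer spectra of the dualizable objects in the completed stalks of a tensor-triangulated category. As is pointed out there, the completed stalks of the stable homotopy category are the telescopic categories $\Sp_{T(n)}$. Burklund, Hahn, Levy, and Schlank \cite{BHLS} have since shown that $\Sp_{T(n)}\neq\Sp_{K(n)}$ for $n\ge2$. The basic case of the program has therefore remained open:

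\begin{question}
Is every thick tensor-ideal of $\Sp_{T(n)}^{\dual}$ generated by the localization of a finite spectrum?
\end{question}

There are good reasons to expect a positive answer. It is positive for $n\le1$, where the two localizations agree. At every height, the compact objects of $\Sp_{T(n)}$ and of $\Sp_{K(n)}$ have the same thick subcategories, and the nilpotence theorem implies that $K(n)$-localization is conservative on $\Sp_{T(n)}^{\dual}$. Our main result is that the answer is nevertheless negative.

\begin{thma}[Corollary \ref{cor:main}]
For every $n\ge2$ and every prime $p$, the Balmer spectrum $\Spc(\Sp_{T(n)}^{\dual})$ has cardinality $2^{2^{\aleph_0}}$ and is not Noetherian.
\end{thma}

The new ideals cannot be seen by Morava $E$-theory.

\begin{thmb}[Theorem \ref{thm:main} and Corollary \ref{cor:main}]
Let $n\ge2$.
\begin{enumerate}
\item There are dualizable $T(n)$-local spectra $X_\Sigma$, indexed by the subsets $\Sigma\subseteq\mathbb N$, such that each $L_{K(n)}X_\Sigma$ generates $\mathcal D_{n-1}$, but $X_\Sigma\notin\thick{X_{\Sigma'}}$ whenever $\Sigma'\setminus\Sigma$ is infinite.
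\item There is a map $f$ in $\Sp_{T(n)}^{\dual}$ with $L_{K(n)}f=0$ and $f^{\otimes k}\ne0$ for all $k\ge1$.
\end{enumerate}
\end{thmb}

Thus the thick subcategory theorem and the nilpotence theorem, both of which hold for compact $T(n)$-local spectra, fail for dualizable ones.

\subsection*{Euler classes and growth rates}

The cyclotomic extensions of Carmeli, Schlank, and Yanovski \cite{CSY} provide a $\mathbb Z_p$-tower of Galois extensions of the $T(n)$-local sphere $\unit$. A faithful character of the $j$-th Galois group has an Euler class $a_j\colon\unit\to P_j$, with $P_j$ invertible. Fix a suitable finite spectrum $F$ of type $n-1$ with a $v_{n-1}$-self map $v$. To a dualizable spectrum $Y$ we attach the function
\[
\nu_Y(j)=\inf\{N\mid v^N\otimes a_j\otimes Y=0\}.
\]
Upper bounds on its exponential growth rate define thick tensor-ideals. The negative answer to the question comes from comparing two results.

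\begin{thmc}[Theorem \ref{thm:lower}]
There is $\lambda>1$ such that $\nu_F(j)>\lambda^j$ for all large $j$.
\end{thmc}

\begin{thmd}[Theorem \ref{thm:construction} and Proposition \ref{prop:type}]
For every $\mu>1$ there is a dualizable $T(n)$-local spectrum $X$ such that $L_{K(n)}X$ generates $\mathcal D_{n-1}$ and $\nu_X(j)\le\mu^j$ for all large $j$.
\end{thmd}

Theorem C is a quantitative form of the failure of the telescope conjecture. From \cite{BHLS} we use only the qualitative fact that the infinite cyclotomic extension is not faithful. We amplify it with multiplicative norms, each of which lowers $j$ by one and shrinks the exponent of $v$ by a fixed factor. The use of power operations to lower such exponents is modelled on Hahn \cite{Hahn}.

The following picture motivates Theorem D, although it plays no role in the proof. If $\rho^{1/s}<\lambda$, a series $\sum_l v^{\rho^l}a_{sl}$ would vanish in $E$-theory without being nilpotent. No such series exists, because its terms are sections of different invertible objects. We build instead a substitute for the Koszul complex on its even and odd parts. It has infinitely many cells, all but finitely many of which cancel in $K(n)$-homology.

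\subsection*{Auxiliary results and earlier work}

Section \ref{sec:tools} contains two results about finite spectra. We use them as tools, prove them in full, and make no claim of priority for them. The first says that $F/v^N$ has a $v_n$-period which is linear in $N$. Polynomial bounds at height two go back to Oka \cite{Oka}. Our proof uses James--Hopf invariants, in the spirit of the filtration in \cite{DHS}. The second says that a map which vanishes in $K(h)$-homology becomes $T(h)$-locally null after smashing with some finite spectrum of type $h$. Its proof uses a model for Mitchell's filtration of $\Omega SU(k)$ \cite{Mitchell} and lifts $p$-power powers of $MU$-primitives to homotopy. Lifting results of this kind appear in \cite{BHLM}, where they rest on forthcoming work of Burklund.

\section{Recollections on telescopic homotopy theory}

\subsection{Conventions}

We fix a prime $p$ and a height $n\ge2$. Spectra are $p$-local and $S$ is the sphere. We write $\cC=\Sp_{T(n)}$, with unit $\unit$, and regard finite spectra as objects of $\cC$ by localizing them. The thick tensor-ideal of $\cC^{\dual}$ generated by $X$ is $\thick X$. Let $E$ be Morava $E$-theory of height $n$, let $I_k=(p,u_1,\dots,u_{k-1})$, and put $u=u_{n-1}$. We use the associative $E$-algebras $\bar E=E/I_{n-1}$ and $K=\bar E/u$.

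By the nilpotence and thick subcategory theorems \cite{HS98}, the functor $K_*$ is conservative on $\cC^{\dual}$, and tensoring with a non-zero compact object is conservative on $\cC$. The latter implies that $X\in\cC$ is dualizable as soon as $X\otimes V$ is dualizable for one finite spectrum $V$ of type $n$.

A map $f$ \emph{kills} an object $Y$ if $f\otimes Y=0$. When composing maps we suppress suspensions and twists by invertible objects.

\begin{lemma}\label{lem:kill}
If $Y'\to Y\to Y''$ is a cofiber sequence, $f$ kills $Y'$, and $g$ kills $Y''$, then $f\circ g$ kills $Y$. If $f$ and $g$ kill every term of a sequence $Y_0\to Y_1\to\cdots$, then $f\circ g$ kills its colimit.
\end{lemma}

\begin{proof}
The map $g\otimes Y$ lifts to $Y'$, where $f$ annihilates it. A sequential colimit is an extension of $\bigoplus_i\Sigma Y_i$ by $\bigoplus_iY_i$.
\end{proof}

Fix a finite ring spectrum $F$ of type $n-1$ and an integer $m\ge1$ such that $p^m$ kills $F$. By \cite{HS98} there is a $v_{n-1}$-self map $v\colon\Sigma^dF\to F$ with $d$ even, $K_*v=0$, and $v\otimes F=F\otimes v$. Put $M_N=F/v^N$. Its unit $\iota\colon S\to F\to M_N$ is non-zero in $K$-homology.

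\begin{lemma}\label{lem:v}
\begin{enumerate}
\item If $v^N$ kills $Y$, then $f\circ(v^N\otimes X)=0$ for every $f\colon F\otimes X\to Y$.
\item The map $v^{2N}$ kills $M_N$.
\item In $\cC$ we have $F\simeq\colim_N\Sigma^{-Nd-1}M_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), factor $f$ as $F\otimes X\to F\otimes DF\otimes Y\to Y$. For (2), note that $F\otimes M_N$ is the cofiber of $F\otimes v^N=v^N\otimes F$. So $v^N\otimes M_N$ vanishes on $F\otimes F$ and is annihilated by the boundary map, whence its square is zero. Part (3) holds because $v^{-1}F$ is $T(n)$-acyclic.
\end{proof}

\subsection{Tate vanishing}

Let $\T$ be the circle group, with standard character $L$ and subgroups $C_{p^r}$. We write $y_r\colon S^0\to S^L$ for the Euler class of $C_{p^r}$. The finite localization $L_h^fS$ is given the trivial action.

\begin{lemma}\label{lem:tate}
Let $h\ge1$, let $G=C_{p^r}$ with $r\ge1$, and let $X$ be a finite genuine $G$-spectrum. Assume that $X$ has a tensor factor of type $\ge h$ with trivial action, or that $r=1$ and $\Phi^GX$ has type $\ge h$. Then $X'=X\otimes L_h^fS$ splits as the product of its Borel part $\mathrm{Map}(EG_+,X')$ and its geometric part $\widetilde EG\otimes X'$, and $y_r$ acts nilpotently on the Borel part.
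\end{lemma}

\begin{proof}
Both claims follow once $(X')^{tH}=0$ for all $H\le G$; for the second, apply this to $X\otimes DX$. Kuhn \cite{Kuhn} proved that the Tate construction of a $T(h)$-local spectrum is $T(h)$-acyclic. In the first case $(X')^{tH}$ is also $T(h)$-local, being an $L_h^fS$-module smashed with a finite spectrum of type $\ge h$. The second case reduces to the first, since $(X')^{tC_p}\simeq(\Phi^GX\otimes L_h^fS)^{tC_p}$.
\end{proof}

We will use this with $h=n-1$ to construct maps. If the source or the target of a map of finite $G$-spectra has $F$ as a tensor factor, then smashing the target with $L_{n-1}^fS$ inverts $v$ on the group of such maps. Maps and relations can therefore be specified on the two parts separately, at the cost of a power of $v$.

\subsection{The Euler classes of the cyclotomic tower}

By \cite{CSY}, the cyclotomic extensions $\unit[\omega_{p^i}]$ are faithful $(\mathbb Z/p^i)^\times$-Galois extensions of $\unit$. Taking fixed points for the torsion subgroup of $\mathbb Z_p^\times$ yields a tower of faithful Galois extensions $\unit=R_0\to R_1\to\cdots$. We identify their groups with the $C_{p^j}$, linked by the $p$-th power maps. By Galois descent \cite{Mathew},
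\[
\Theta_j\colon\cC^{B\T}\to\cC,\qquad \Theta_j(X)=(R_j\otimes X)^{hC_{p^j}},
\]
is a $\cC$-linear symmetric monoidal functor, and $\Theta_{j+1}$ takes the pullback of $X$ along the $p$-th power map of $\T$ to $\Theta_j(X)$. Applying $\Theta_j$ to $S(L)_+\to S^0\to S^L$ gives a cofiber sequence of dualizable objects
\[
Z_j\xrightarrow{\ \epsilon_j\ }\unit\xrightarrow{\ a_j\ }P_j
\]
with $P_j$ invertible. The power map $S^L\to S^{L^p}$ induces $\delta_j\colon P_j\to P_{j-1}$, and $\delta_ja_j=a_{j-1}$.

\begin{lemma}\label{lem:euler}
\begin{enumerate}
\item The map $a_j$ kills $E$. In particular $K_*a_j=0$ and $K_*Z_j\ne0$.
\item Let $i\le j$. Then $a_i$ kills $Z_j$, and $\delta_i\otimes Z_j$ is multiplication by $p$ on $\Sigma^2Z_j$. Moreover $Z_i\otimes Z_j\simeq Z_j\oplus\Sigma Z_j$ and $DZ_j\simeq\Sigma^{-1}Z_j$.
\item For $j\ge m$, the map $F\otimes a_{j-m}$ extends along $F\otimes a_j^2$.
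\end{enumerate}
\end{lemma}

\begin{proof}
The map $a_j$ kills $R_j$, and the Galois extension $E\otimes R_j$ of $E$ is a non-zero free $E$-module \cite{Mathew}. This gives (1). Part (2) holds because $S(L)_+\otimes X=\T_+\otimes X$ depends only on the underlying object of $X$. For (3), write $a_{j-m}=\delta\circ a_j$, where $\delta$ is a composite of $m$ maps $\delta_i$. Both $F\otimes\delta$ and $F\otimes a_j$ kill $Z_j$. Hence $F\otimes a_{j-m}$ kills the fiber of $a_j^2$, which is an extension of $Z_j\otimes P_j$ by $Z_j$.
\end{proof}

The next proposition is the only place where we use the disproof of the telescope conjecture. The result we need is that for $n\ge2$ not every $T(n)$-local spectrum is cyclotomically complete; equivalently, $\unit[\omega_{p^\infty}]$ is not faithful. See \cite[Section 1.1 and Section 6]{BHLS}.

\begin{proposition}\label{prop:bhls}
Let $Y\in\cC$ be compact and non-zero, and let $t\ge1$. Then $a_j^t$ does not kill $Y$ for large $j$.
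\end{proposition}

\begin{proof}
Otherwise Lemma \ref{lem:euler}(3) shows that every $a_j$ kills $Y'=F\otimes Y$. Then $Y'$ is a retract of each $Y'\otimes Z_j$, so any composite of $m$ maps $\delta_i$ kills $Y'$. It follows that $\colim_jDP_j\otimes Y'=0$, so that $\colim_jDP_j=0$ and $\unit\simeq\colim_jDZ_j$.

As a $C_{p^j}$-space, $S(L)$ is the mapping torus of a generator acting on $C_{p^j}$, compatibly in $j$. Hence $\unit\simeq R_\infty^{h\mathbb Z}$ for $R_\infty=\colim_jR_j$, and $R_\infty$ is faithful. By Tate vanishing, $R_\infty$ is obtained from $\unit[\omega_{p^\infty}]$ by taking orbits for a finite group. So $\unit[\omega_{p^\infty}]$ is faithful, a contradiction.
\end{proof}

\subsection{A growth function}

\begin{definition}
For $Y\in\cC^{\dual}$, let $\nu_Y(j)\in\mathbb N\cup\{\infty\}$ be the least $N$ such that $v^N\otimes a_j$ kills $Y$.
\end{definition}

\begin{lemma}\label{lem:nu}
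\begin{enumerate}
\item The function $\nu_Y$ is non-decreasing. It does not increase on passing to a retract of $Y\otimes Y'$, and $\nu_{F\otimes Y}=\nu_Y$.
\item For a cofiber sequence $Y'\to Y\to Y''$ we have $\nu_Y(j-m)\le\nu_{Y'}(j)+\nu_{Y''}(j)$.
\item If $Y\in\thick X$, then there is $C$ with $\nu_Y(j-C)\le C\nu_X(j)$ for all $j\ge C$.
\item If $\nu_Y(j-m)>2N$, then $\nu_{Y\otimes M_k}(j)>N$ for some $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear; the last equality uses that $F$ is a ring. Part (2) follows from Lemma \ref{lem:kill} and Lemma \ref{lem:euler}(3), and (3) follows from (1) and (2). If $v^N\otimes a_j$ kills every $Y\otimes M_k$, then $v^{2N}\otimes a_j^2$ kills $Y\otimes F$ by Lemma \ref{lem:v}(3). This gives (4).
\end{proof}

\section{Two results on finite spectra}\label{sec:tools}

The aim of this section is to prove the following two statements.

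\begin{theorem}\label{thm:period}
There is a constant $\kappa$ with the following property. For every $N\ge1$ there are an integer $N'$ with $N\le N'\le\kappa N$ and a map $S^{N'd}\to M_N$ whose Hurewicz image in $K_*M_N$ is a non-zero multiple of $\iota$.
\end{theorem}

\begin{theorem}\label{thm:exact}
Let $h\ge1$ and let $f\colon S\to X$ be a map of spectra with $K(h)_*f=0$. Then there is a finite spectrum $Y$ of type $h$ such that $f$ kills $Y\otimes L_h^fS$.
\end{theorem}

We use Burklund's theorem \cite[Theorem 1.4]{Burklund} that there are generalized Moore spectra of every type which are $\mathbb E_2$-rings.

\subsection{Lifting powers}

\begin{lemma}\label{lem:frobenius}
Let $A^\bullet$ be an $\mathbb E_2$-algebra in decreasingly filtered spectra, and let $x\in\pi_e(A^0/A^1)$ with $e$ even. Let $w$ be a power of $p$, let $\ell\ge1$, and put $r=p^\ell w$. Then $x^r\otimes1\in\pi_{re}(A^0/A^1\otimes S/p^\ell)$ lifts to $\pi_{re}(A^0/A^{w+1}\otimes S/p^\ell)$.
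\end{lemma}

\begin{proof}
Write $A(i)^j=A^{j-i}$, so that the transition maps give $A\to A(1)\to A(2)\to\cdots$. The boundary of $x$ in $\pi_{e-1}A^1$ defines a map of $A$-modules $\Sigma^{e-1}A(1)\to A$. Let $J_1$ be its cofiber. The class $x$ provides an extension $\xi\colon J_1\to A(1)$ of $A\to A(1)$ which induces $x$ on the quotients by $A$.

Consider the monoidal category of sequences $N_0\to N_1\to\cdots$ of filtered $A$-modules. Let $J_\bullet$ be the free associative algebra on the pointed object $A\to J_1=J_1=\cdots$, that is, the James construction. Its associated graded is the tensor algebra on one class $t$, so $J_i/J_{i-1}\simeq\Sigma^{ie}A(i)$. We define two algebra maps out of it.

The first is the extension $\xi\colon J_\bullet\to A(\bullet)$. It sends $t^i$ to $x^i$.

For the second, let $T_\bullet$ be the free associative algebra, in sequences of filtered spectra, on a copy $t'$ of $S^e(1)$ starting in position one. The identity and the projection $J_1\to J_1\oplus\Sigma^eA(1)$ extend to an algebra map $J_\bullet\to J_\bullet\otimes T_\bullet$, given by $t\mapsto t+t'$ on associated gradeds. Its coefficient of $t'^w$ is a map of sequences $J_\bullet\to\Sigma^{we}J_{\bullet-w}(w)$, which is multiplication by $\binom iw$ on the $i$-th layer.

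Let $\Phi$ be the fiber of the induced map
\[
J_r/J_{r-w-1}\longrightarrow\Sigma^{we}(J_{r-w}/J_{r-2w-1})(w).
\]
For $r-w\le i<r$ we have $\binom iw\equiv-1\pmod p$ by Lucas's theorem, while $\binom rw$ has valuation $\ell$. Hence $\Phi$ is the fiber of $p^\ell$ on the top layer $\Sigma^{re}A(r)$. Evaluate the composite $\Phi\to J_r/J_{r-w-1}\to A(r)/A(r-w-1)$ in filtration $r$ and restrict along $S\to A^0$. The result is a map $\Sigma^{re}D(S/p^\ell)\to A^0/A^{w+1}$, and its adjoint is the required lift.
\end{proof}

\begin{proposition}\label{prop:frobenius}
Let $H$ and $\cR$ be $\mathbb E_2$-rings, let $I=\fib(S\to H)$, and write $S/I^s=\cofib(I^{\otimes s}\to S)$. Let $\ell\ge1$ and $c=4p^\ell+1$. Suppose that $x\in\pi_*(\cR\otimes H)$ has even degree and lifts to $\cR\otimes S/I^c$. Then, for every power $w$ of $p$, the class $x^{p^\ell w}\otimes1$ lifts to $\cR\otimes S/I^w\otimes S/p^\ell$.
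\end{proposition}

\begin{proof}
Put $r=p^\ell w$. Let $I^\bullet$ be the filtered spectrum formed by the $I^{\otimes j}$, and let $A$ be the free filtered $\mathbb E_2$-algebra on it. Its summand of arity $r$ is
\[
A_r=(\mathrm{Conf}_r(\mathbb R^2)_+\otimes\Psi)_{h\Sigma_r},\qquad\Psi=(I^\bullet)^{\otimes r}.
\]
The algebras $A^0$ and $A^0/A^1$ are free on $S$ and $H$, so there are compatible ring maps $A^0\to S$ and $A^0/A^1\to H$.

Since $I\to S$ kills $H$, the filtered spectrum $H\otimes I^\bullet$ is the sum of $H$ and of objects concentrated in a single filtration. Any tensor product with an object of the latter kind has null transition maps. By induction on $r$, each $\Psi^{j+1}\to\Psi^j$ with $j\ge0$ kills $H$, and hence kills $\Sigma_{r+}\otimes H$ equivariantly. The object $\mathrm{Conf}_r(\mathbb R^2)_+\otimes S/I^s$ has a filtration with at most $s+2r$ layers, each of the form $\Sigma_{r+}\otimes H\otimes Y$. Therefore
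\[
A_r^{j+s+2r}\to A_r^j\quad\text{kills}\quad S/I^s.
\]

In particular $A_r^0\to S\to S/I^w$ extends over $A_r^0/A_r^{w+2r}$. The composite of this extension with $S/I^w\to H$ differs from the map through $A^0/A^1$ by a map out of $\Sigma A_r^{w+2r}$. By the case $s=1$, the two maps agree on $A_r^0/A_r^{w+4r+1}$.

Now apply Lemma \ref{lem:frobenius} to the filtered ring $\cR\otimes A^{c\bullet}$ and to the given lift of $x$, placed in arity one. Project the result to arity $r$. Since $c(w+1)\ge w+4r+1$, its image in $\cR\otimes S/I^w\otimes S/p^\ell$ lifts $x^r\otimes1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:period}]
Take $\cR=S$, let $H$ be a finite $\mathbb E_2$-ring of type $n$, and let $\ell=2m$, so that $p^\ell$ kills every $M_N$. A $v_n$-self map of $S/I^c$ yields a class $x\in\pi_eH$, with $e$ a positive multiple of $d$, which lifts to $S/I^c$ and whose Hurewicz image in $K_*H$ is a non-zero multiple of the unit.

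By the thick subcategory theorem some $I^{\otimes t}\to S$ kills $M_1$. So $\iota\colon S\to M_N$ extends over $S/I^{tN}\otimes S/p^\ell$. Let $w$ be the least power of $p$ exceeding $tN$, and lift $x^{p^\ell w}\otimes1$ to $S/I^w\otimes S/p^\ell$. As $I\to S$ vanishes in $K$-homology, the image of $K_*(S/I^w)$ in $K_*(S/I^{tN})$ is spanned by the unit. Comparing with $H$, we see that the lift has the required Hurewicz image in $M_N$. We may take $N'=p^\ell we/d$.
\end{proof}

\subsection{Killing a map by a finite spectrum}

\begin{lemma}\label{lem:primitive}
Let $\cR$ be a connective $\mathbb E_2$-ring in which $p^\ell=0$, and let $x\in MU_*\cR$ be a primitive class of even degree. Then $x^{p^i}$ lifts to $\pi_*\cR$ for large $i$.
\end{lemma}

\begin{proof}
Recall that for every $\varepsilon>0$ the Adams--Novikov spectral sequence of a connective spectrum has a vanishing line of slope $\varepsilon$ on some finite page. Indeed, this holds on $E_2$ after smashing with one of Smith's torsion-free finite complexes \cite[Appendix C]{Ravenel}, the property is generic \cite{HPS}, and the thick subcategory theorem applies.

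By the Leibniz rule we may replace $x$ by a $p$-power power which lifts to $\cR\otimes S/I^c$, where $H=MU$. Proposition \ref{prop:frobenius} then shows that $x^{p^\ell w}$ survives to the page $E_w$. Its degree is linear in $w$, so it is a permanent cycle for large $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Let $Q_i^k$ be the complex manifold of those quotient modules of $\mathbb C[z]^k$ which have dimension $i$ and are supported in the open unit disc. Direct sum over disjoint little discs makes $\coprod_iQ_i^k$ an $\mathbb E_2$-space over $\coprod_iBU(i)$. Its Thom spectrum $\cR=\bigoplus_i\cR_i$ is a graded $\mathbb E_2$-ring, and we call $i$ the weight.

The support condition does not affect the homotopy type of $Q^k_i$. Without it, the Hermite normal form gives a paving by $\binom{i+k-1}{k-1}$ affine spaces. Since $Q_1^k\simeq\mathbb{CP}^{k-1}$ and $\mathrm{Sym}^iH_*\mathbb{CP}^{k-1}\to H_*BU(i)$ is split injective, a count of ranks shows that $H_*\cR$ is polynomial on $k$ even classes of weight one. In particular each $\cR_i$ is finite. Let $\sigma\in\pi_2\cR_1$ be the bottom cell. Passing to the colimit over $k$ and inverting $\sigma$ turns $\cR$ into periodic complex bordism $MUP$.

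For large $k$ choose homogeneous classes $\tilde v_0,\dots,\tilde v_{h-1}\in\pi_*\cR$ which map to $p,v_1,\dots,v_{h-1}$ up to powers of $\sigma$. Let $\cN=\cR/(\tilde v_0,\dots,\tilde v_{h-1})$. The module map $f\otimes\cN$ gives a class in
\[
\pi_0(\End_{\cR}(\cN)\otimes L_h^fS\otimes X).
\]
In the colimit, $\End_\cR(\cN)\otimes L_h^fS$ becomes a sum of shifts of $v_h^{-1}MU/(p,\dots,v_{h-1})$, which is a sum of shifts of $K(h)$ \cite{Wurgler}. The class therefore vanishes there. We fix $k$ so large that it is annihilated by a power of $\sigma$.

Let $E'$ be Morava $E$-theory of height $h$, with maximal ideal $\mathfrak m$. The Morava stabilizer group acts on the polynomial ring $E'_*\cR/\mathfrak m$ through a finite quotient. So $\sigma$ can be completed to a system of parameters $\sigma,z_1,\dots,z_{k-1}$ by homogeneous invariants. Let $V$ be a generalized Moore spectrum of type $h$ which is an $\mathbb E_2$-ring. By Morava's change of rings theorem, the $z_i$ lift to primitives of $MU_*(\cR\otimes V)$ once we multiply them by powers of $v_h$ and pass to $p$-power powers. By Lemma \ref{lem:primitive} we may assume that they lift to $\pi_*(\cR\otimes V)$. Put
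\[
\cM'=(\cR\otimes V)/(z_1,\dots,z_{k-1}),\qquad\cM=\cN\otimes_\cR\cM'.
\]

The parameters form a regular sequence. Hence $\sigma$ acts injectively on $E'_*\cM'\neq0$, and bijectively in large weights. The $\tilde v_i$ lie in $\mathfrak mE'_*\cR$, so they act nilpotently on $E'_*\cM'$. It follows that in large weights $E'_*\cM$ is non-zero and $\sigma$ acts bijectively on it. Thus, for large $i$, the finite spectrum $Y=\cM_i$ has type $h$, and all powers of $\sigma$ on it become equivalences after smashing with $L_h^fS$. By the choice of $k$, the map $f$ kills $Y\otimes L_h^fS$.
\end{proof}

\section{The growth rate of the sphere}\label{sec:lower}

In this section we prove the following. Theorem C is the case $b=0$, since $Z_0\simeq\unit\oplus\Sigma\unit$.

\begin{theorem}\label{thm:lower}
There is $\lambda>1$ such that, for every $b\ge0$, we have $\nu_{Z_b}(j)>\lambda^j$ for all large $j$.
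\end{theorem}

Fix $b$. We allow ourselves to test relations after adjoining an auxiliary torsor under a large cyclic group.

\begin{definition}
A map $g$ in $\cC^{BC_{p^r}}$ is \emph{$j$-negligible} if $g\otimes a_j$ kills $Z_b$ after inflation along the power map $C_{p^k}\to C_{p^r}$, for some $k\ge r$. Here $a_j$ and $Z_b$ carry the trivial action.
\end{definition}

A $j$-negligible map is $(j-1)$-negligible, and every map which factors through it is $j$-negligible.

\subsection{Norms}

Let $\Nm$ denote the multiplicative norm along $C_{p^r}\subset C_{p^{r+1}}$. It commutes with inflation, and it takes an object with trivial action to its $p$-th tensor power. For $r\ge1$ we have $\Nm(y_r)\simeq y_{r+1}^p$, because $S^L\to S^{L^i}$ is a $p$-local Borel equivalence for $i$ prime to $p$.

\begin{lemma}\label{lem:norm}
If $j\ge1$ and $g\colon X\to X'$ is $j$-negligible, then $\Nm g$ is $(j-1)$-negligible.
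\end{lemma}

\begin{proof}
Using the diagonal of $Z_b$, we see that $g\otimes a_j$ kills $Z_b$ if and only if $g\otimes\epsilon_b$ lifts along $X'\otimes\epsilon_j$. Given such a lift, its norm lifts $\Nm g\otimes\epsilon_b^{\otimes p}$ to $\Nm X'\otimes Z_j^{\otimes p}$. The diagonal $S(L)\to S(L)^p$ and the multiplication $S(L)^p\to S(L^p)$ are $\T\times C_p$-equivariant. They induce $C_p$-equivariant maps $Z_b\to Z_b^{\otimes p}$ and $Z_j^{\otimes p}\to Z_{j-1}$ over $\unit$. Composing with these gives the lift we need.
\end{proof}

In the next lemma $\Nm$ is the norm from the trivial group to $C_p$.

\begin{lemma}\label{lem:contract}
There are integers $c,C,t\ge1$ such that, for all $i\ge0$, the map $v^{ti+C}\otimes y_1^c$ factors through $\Nm(v^{(t+1)i})\otimes y_1^{pc}$ in $\cC^{BC_p}$.
\end{lemma}

\begin{proof}
Let $\Delta\colon S^d\to\Nm S^d$ be the diagonal, which is a suspended Euler class. The self-map $\Nm v\circ\Delta$ of $\Nm F$ has geometric fixed points $v$. Apply Lemma \ref{lem:tate} with $h=n-1$, and choose $c$ such that $y_1^c$ vanishes on the Borel part of $F\otimes L^f_{n-1}S$. Consider the maps between the localizations of $F$ and $\Nm F$ which are zero on Borel parts and the identity on geometric fixed points. Clearing denominators, we obtain maps of finite $C_p$-spectra
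\[
\alpha\colon F\to\Nm F,\qquad\beta\colon\Nm F\otimes S^{pcL}\to F\otimes S^{cL},
\]
of degrees divisible by $d$, and an integer $C$, such that
\[
\Nm v\circ\Delta\circ\alpha=\alpha\circ v,\qquad\beta\circ y_1^{pc}\circ\alpha=v^C\otimes y_1^c.
\]

The cofiber of $\Nm v$ has geometric fixed points $M_1$, of type $n$. By Lemma \ref{lem:tate} with $h=n$, some $\Delta^t$ kills this cofiber in $\cC^{BC_p}$. So $\Delta^t\otimes\Nm F=\Nm v\circ\gamma$ for a twisted self-map $\gamma$ of $\Nm F$. As $\Delta$ commutes with all maps, $\Delta^{ti}\otimes\Nm F=(\Nm v)^i\gamma^i$. Therefore
\[
v^{ti+C}\otimes y_1^c=\beta\,y_1^{pc}\,\alpha\,v^{ti}=\beta\,y_1^{pc}\,(\Nm v)^{ti}\Delta^{ti}\alpha=\beta\,y_1^{pc}\,(\Nm v)^{(t+1)i}\gamma^i\alpha.\qedhere
\]
\end{proof}

\subsection{Removing the auxiliary torsor}

\begin{proposition}\label{prop:notneg}
There is no $c$ such that $F\otimes y_1^c$ is $j$-negligible for all $j$.
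\end{proposition}

\begin{proof}
Suppose that there is. Since $n\ge2$, we can choose $r$ with
\[
M:=cp^{r-1}+1<p^{nr}-p^{nr-1}.
\]
Put $G=C_{p^r}$, $y=y_r$, and $q=p^{nr}$, so that $K^*BG=K^*[y]/y^q$. Let $X$ be the norm of $F$ from $C_p$ to $G$. It is a finite $G$-spectrum with $\Phi^GX\simeq F$. By Lemma \ref{lem:norm}, the map $X\otimes y^{M-1}$ is $j$-negligible for all $j$. So is its adjoint
\[
\omega\colon\unit\to S^{(M-1)L}\otimes X\otimes DX.
\]

\emph{Step 1: the class $y\omega$ is non-zero in $\pi_*(K\otimes X\otimes DX)^{hG}$.} Otherwise $y^M$ kills $K\otimes X$. The finitely generated $E^*BG$-module $\cM=\pi_*(\bar E\otimes X)^{hG}$ then satisfies $y^M\cM\subseteq u\cM$. Put $y'=[p^{r-1}](y)$. By the localization theorem,
\[
\cM[1/y']\cong\pi_*\bigl(F\otimes\bar E^{hG}[1/y']\bigr).
\]
This is non-zero, because $\bar E^{hG}[1/y']$ is a non-zero module over $\bar E[1/u]$, a field of height $n-1$. So the support of $\cM$ contains a point over $\mathbb F_{p^n}(\!(u)\!)$ at which $y$ is a torsion point of exact order $p^r$. The determinant trick shows that $y^M/u$ is integral at this point.

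On the other hand, normalize the valuation by $\mathrm{val}(u)=1$. Modulo $I_{n-1}$, the series $[p](y)$ begins with $uy^{p^{n-1}}$, up to a unit, and has Weierstrass degree $p^n$. Its Newton polygon shows that points of order $p$ have valuation $1/(p^n-p^{n-1})$, and that each further division by $p$ divides the valuation by $p^n$. So $\mathrm{val}(y^M)=M/(p^{nr}-p^{nr-1})<1$, a contradiction.

\emph{Step 2: there is a finite spectrum $Y$ of type $n$ such that $Y\otimes y^{q-2}$ is $j$-negligible for all $j$.} Let $\Omega=\fib(\omega)$. By Step 1, the image of $\pi_*(K\otimes\Omega)^{hG}\to K^*BG$ lies in $(y^2)$. By Tate vanishing, the image of $K_*(\Omega_{hG})\to K_*BG$ is thus annihilated by $y^{q-2}$. Dually, the equivariant map
\[
\Omega\to\unit\xrightarrow{\ y^{q-2}\ }S^{(q-2)L}
\]
vanishes in Borel $K$-cohomology. As $(-)^{hG}$ commutes with tensoring with $K$ in $\cC$, this map is a class in $\pi_0(D\Omega\otimes S^{(q-2)L})^{hG}$ with trivial Hurewicz image. By Theorem \ref{thm:exact} it kills some $Y$ of type $n$. Then $Y\otimes y^{q-2}$ factors through $Y\otimes\omega$, which proves the claim.

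Since $[p^r](y)=0$ in $K^*\mathbb{CP}^{q-1}$, we may arrange in the same way that the $\T$-map $S(qL)_+\to S^0\to S^{L^{p^r}}$ kills $Y$. Then $Y\otimes a_{j-r}$ extends along $Y\otimes a_j^q$ for all $j\ge r$.

\emph{Step 3: specialization to the cyclotomic tower.} Let $j\ge r$ and put $Y'=Y\otimes Z_b$, a non-zero compact object. Choose $k$ such that $y^{q-2}\otimes a_j$ kills $Y'$ over $C_{p^k}$. Here $y$ is the restriction of the $\T$-equivariant Euler class of $L^{p^{k-r}}$. Induce this relation from $C_{p^k}$ to $\T$, which tensors it with $S(L^{p^k})_+$, and apply $\Theta_{j+k-r}$. The Euler class becomes $a_j$ and the sphere becomes $Z_{j-r}$. We find that $a_j^{q-1}$ kills $Z_{j-r}\otimes Y'$.

Hence $Y'\otimes a_j^{q-1}$ extends along $Y'\otimes a_{j-r}$, and therefore along $Y'\otimes a_j^q$. That is,
\[
Y'\otimes a_j^{q-1}=\varphi\circ(Y'\otimes a_j^{q-1})
\]
for an endomorphism $\varphi$ which factors through $a_j$. Since $K_*\varphi=0$, the map $1-\varphi$ is invertible. So $a_j^{q-1}$ kills $Y'$ for all $j\ge r$, contradicting Proposition \ref{prop:bhls}.
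\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Take $c,C,t$ from Lemma \ref{lem:contract}, and put $\theta=t/(t+1)$ and $\lambda=\theta^{-1/2}$. These do not depend on $b$.

Suppose that $v^N\otimes y_1^c$ is $j$-negligible. By Lemma \ref{lem:norm}, $\Nm(v^N)\otimes y_2^{pc}$ is $(j-1)$-negligible. So is $\Nm(v^N)\otimes y_1^{pc}$, since the inflation of $y_1$ factors through $y_2$. By Lemma \ref{lem:contract}, $v^{N_1}\otimes y_1^c$ is then $(j-1)$-negligible for some $N_1\le\theta N+t+C$.

Now assume that $\nu_{Z_b}(j)\le\lambda^j$ for infinitely many $j$. For each of them, apply the previous paragraph $\lceil j/2\rceil$ times. This gives a constant $N_0$ such that $v^{N_0}\otimes y_1^c$ is $\lfloor j/2\rfloor$-negligible for infinitely many $j$, and hence $j$-negligible for all $j$. By Lemma \ref{lem:tate} a power of $y_1$ kills $M_{N_0}$, so some $F\otimes y_1^{c'}$ factors through $v^{N_0}\otimes y_1^c$. This contradicts Proposition \ref{prop:notneg}.
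\end{proof}

\section{Dualizable spectra of slow growth}

Call a sequence of integers $\be=(e_0,e_1,\dots)$ \emph{admissible} if it is non-decreasing and $e_l\ge l+2$ for all $l$.

\begin{theorem}\label{thm:construction}
There is a constant $\rho>1$ with the following property. For every $s\ge3m$ there are a constant $C$, a finite spectrum $W$ of type $n-1$, a dualizable spectrum $X(\be)$ for each admissible $\be$, and a dualizable spectrum $X[\tau]$ for each initial segment $\tau=(e_0,\dots,e_{l-1})$, such that:
\begin{enumerate}
\item $\nu_{X(\be)}(sl-s-m)\le C\rho^le_{l-1}$ for all $l\ge2$;
\item if $\be$ extends $\tau$ and $e_l\ge2k$, then $X(\be)\otimes M_k\simeq X[\tau]\otimes M_k$;
\item $X[\tau]$ maps to a sum of two shifts of $W\otimes Z_{s(l+1)}$ with fiber killed by a power of $v$.
\end{enumerate}
\end{theorem}

It is essential that $\rho$ does not depend on $s$.

\subsection{One step}

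Fix $s\ge3m$. We first turn the Euler class into a self-map.

\begin{lemma}\label{lem:thom}
There are a finite spectrum $W=F\otimes W_0$ of type $n-1$, integers $c,c'\ge0$, and a map of $C_{p^s}$-spectra $t\colon\Sigma^{cd}W\to W\otimes S^{-L}$ whose cofiber is killed by $v^{c'}$.
\end{lemma}

\begin{proof}
Put $h=n-1$. The map $(L_{T(h)}S^{L-2})^{hC_{p^s}}\to L_{T(h)}S$ is surjective in $K(h)$-homology, by Tate vanishing and the Thom isomorphism. Apply Theorem \ref{thm:exact} to the map from $S$ to its cofiber. We obtain a finite $Y$ of type $h$ and a $T(h)$-local Borel equivalence $Y\simeq Y\otimes S^{L-2}$.

Let $W=F\otimes Y\otimes\bigoplus_{0\le i<d}S^i$, so that $\Sigma W\simeq W$ after inverting $v$. Then $W\otimes L_h^fS$ and $W\otimes S^{-L}\otimes L_h^fS$ have equivalent Borel parts. Their geometric parts are equivalent through the Euler class. By Lemma \ref{lem:tate} the two are equivalent, and clearing denominators gives $t$.
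\end{proof}

Put $A_l=W\otimes Z_{sl}$. Inducing $t$ to $\T$ and applying $\Theta_{s(l+1)}$ gives a map $t_l$ whose cofiber is killed by $v^{c'}$. Consider the composite
\[
x_l\colon\Sigma^{cd}A_l\xrightarrow{\ t_l\ }A_l\otimes DP_{s(l+1)}\xrightarrow{\ Da_{s(l+1)}\ }A_l.
\]
By Lemma \ref{lem:euler}(2), the cofiber of the second map is $\Sigma^{-1}(A_{l+1}\oplus\Sigma A_{l+1})$.

The next lemma says that $A_l\oplus\Sigma A_l$ has a $v$-adically small perturbation which agrees with a shift of $A_{l+1}\oplus\Sigma A_{l+1}$ up to controlled $v$-torsion.

\begin{lemma}\label{lem:step}
Let $U$ be a shift of $A_l\oplus\Sigma A_l$ and let $N\ge1$. There are a shift $U''$ of $A_{l+1}\oplus\Sigma A_{l+1}$, an extension $U'$ of two shifts of $A_l$, and maps
\[
U\otimes M_N\xleftarrow{\ \phi\ }U'\xrightarrow{\ g\ }U''
\]
such that $K_*\phi$ is injective with the same image as $K_*(U\otimes\iota)$, and $\fib(g)$ is killed by $v^{4\kappa N+C_0}$. Here $\kappa$ is an integer as in Theorem \ref{thm:period}, and $C_0$ depends only on $s$.
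\end{lemma}

\begin{proof}
We may assume that $U=A_l\oplus\Sigma A_l$. Apply Theorem \ref{thm:period} to $2N+c+1$ and reduce modulo $v^N$. This gives $z\colon S^{N'd}\to M_N$ with $2N+c+1\le N'\le\kappa(2N+c+1)$. Define
\[
U'=\cofib\bigl(x_l\circ v^{N'-c}\colon\Sigma^{N'd}A_l\to A_l\bigr).
\]
Let $g$ be the canonical map to the cofiber $U''$ of $A_l\otimes Da_{s(l+1)}$. Its fiber is $\cofib(t_l\circ v^{N'-c})$, which is killed by $v^{2N'+c'}$.

Since $v^{2N}$ kills $M_N$, Lemma \ref{lem:v}(1) shows that $A_l\otimes\iota$ extends over $\cofib(x_l\circ v^{2N})$. The two components of $\phi$ are
\[
U'\to\cofib(x_l\circ v^{2N})\to A_l\otimes M_N,\qquad U'\to\Sigma^{N'd+1}A_l\xrightarrow{\ z\ }\Sigma A_l\otimes M_N.
\]
As $K_*v=0$, the group $K_*U'$ is an extension of $K_*\Sigma^{N'd+1}A_l$ by $K_*A_l$. Since $N'-c>2N$, its image in $K_*\cofib(x_l\circ v^{2N})$ is $K_*A_l$. So the first component has image $K_*A_l\otimes\iota$ and is injective on $K_*A_l$. The second maps the quotient isomorphically onto $K_*\Sigma A_l\otimes\iota$.
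\end{proof}

\subsection{Splicing the steps together}

\begin{proof}[Proof of Theorem \ref{thm:construction}]
We construct cofiber sequences of dualizable objects
\[
B_l\to X_l\to U_l\xrightarrow{\ \partial_l\ }\Sigma B_l
\]
and integers $N_l$, where $U_l$ is a shift of $A_l\oplus\Sigma A_l$ and $v^{N_l}$ kills $B_l$. We start with $B_0=0$, $X_0=U_0=A_0\oplus\Sigma A_0$, and $N_0=1$.

Given the $l$-th sequence, apply Lemma \ref{lem:step} to $U_l$ and $N_l$, and call the output $(U_l',U_l'',\phi_l,g_l)$. By Lemma \ref{lem:v}(1), the composite of $\partial_l$ with the multiplication $F\otimes U_l\to U_l$ extends to a map $\bar\partial_l\colon U_l\otimes M_{N_l}\to\Sigma B_l$. It satisfies $\bar\partial_l\circ(U_l\otimes\iota)=\partial_l$. Define
\begin{gather*}
X_{l+1}=\fib(\bar\partial_l\phi_l\colon U_l'\to\Sigma B_l),\qquad U_{l+1}=\Sigma^{-e_ld}U_l'',\\
T_l=\fib(v^{e_l}g_l\colon U_l'\to U_{l+1}),\qquad B_{l+1}=X_{l+1}\times_{U_l'}T_l.
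\end{gather*}
We get cofiber sequences $B_{l+1}\to X_{l+1}\to U_{l+1}$ and $B_l\to B_{l+1}\to T_l$. By the second of these we may take
\[
N_{l+1}=(1+4\kappa)N_l+2e_l+C_0.
\]
With $\rho=1+4\kappa$ it follows that $N_l\le C\rho^le_{l-1}$, for a constant $C$ depending only on $s$. Finally, put
\[
X(\be)=\colim_lB_l\in\cC,\qquad X[e_0,\dots,e_{l-1}]=X_{l+1}.
\]
The second definition makes sense because $X_{l+1}$ is constructed before $e_l$ is used. The map $X_{l+1}\to U_l'\to U_l''$ proves (3).

We turn to (2). Suppose that $e_l\ge2k$, and let $i\ge l$. Then $v^{e_i}g_i$ kills $M_k$, so $T_i\otimes M_k\to U_i'\otimes M_k$ has a section. Its pullback is a section of $B_{i+1}\otimes M_k\to X_{i+1}\otimes M_k$ under $B_i\otimes M_k$. Hence $X(\be)\otimes M_k$ is the colimit of a sequence
\[
B_l\otimes M_k\to X_{l+1}\otimes M_k\to B_{l+1}\otimes M_k\to X_{l+2}\otimes M_k\to\cdots.
\]
Let $i>l$. The map $X_i\to U_i$ vanishes in $K$-homology, so $K_*\partial_i$ is injective. By Lemma \ref{lem:step}, $K_*(\bar\partial_i\phi_i)$ is injective with the same image. The maps from $K_*B_i$ to $K_*X_i$ and to $K_*X_{i+1}$ are therefore surjective with the same kernel. So the composite $X_i\otimes M_k\to B_i\otimes M_k\to X_{i+1}\otimes M_k$ is a $K$-equivalence between dualizable objects, and thus an equivalence. This proves (2). The case $l=0$, $k=1$ shows that $X(\be)$ is dualizable.

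It remains to prove (1). For $i\ge1$, the object $T_i$ is built from three pieces, each a sum of shifts of $A_i$ or of $A_{i+1}$. By Lemma \ref{lem:euler}(2), each piece is killed by any composite of $m$ maps $\delta_j$ with $j\le si$. Since $s\ge3m$, the composite $P_{si}\to P_{s(i-1)}$ kills $T_i$. Now $B_{i+1}/B_l$ has a filtration with layers $T_l,\dots,T_i$, from bottom to top. By Lemma \ref{lem:kill} it is killed by $P_{si}\to P_{s(l-1)}$, and hence by $a_{s(l-1)}$. So $a_{s(l-1)}^2$ kills $X(\be)/B_l$, and $v^{N_l}\otimes a_{s(l-1)}^2$ kills $X(\be)$. We conclude by Lemma \ref{lem:euler}(3).
\end{proof}

\begin{proposition}\label{prop:type}
For every admissible $\be$, the spectrum $L_{K(n)}(F\otimes X(\be))$ generates $\mathcal D_{n-1}$.
\end{proposition}

\begin{proof}
By \cite[Sections 2 and 4]{BHN}, the thick tensor-ideal generated by a dualizable $K(n)$-local spectrum is determined by the support of its Morava module. In our case this support lies in $V(I_{n-1})=\{I_{n-1},I_n\}$. So it suffices to show that the perfect $\bar E$-module $\bar E\otimes X(\be)$ is not $u$-torsion.

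If it were, it would be killed by some $v^N$. By Theorem \ref{thm:construction}(3) and Lemma \ref{lem:euler}(1), no $\bar E\otimes X[\tau]$ is torsion. As $\pi_0\bar E$ is a discrete valuation ring, each of them has a shift of $\bar E$ as a retract. Since $e_l\to\infty$, Theorem \ref{thm:construction}(2) shows that $v^N$ kills $\bar E\otimes M_k$ for all $k$. Then $v^{2N}$ kills $\bar E\otimes F$. But $v$ is an equivalence on the non-zero spectrum $F\otimes\bar E[1/u]\otimes F$.
\end{proof}

To deduce Theorem D, choose $s\ge3m$ with $\rho<\mu^s$, put $e_l=l+2$, and take $X=F\otimes X(\be)$. If $\mu<\lambda$, then Lemma \ref{lem:nu}(3) and Theorem \ref{thm:lower} show that $F\notin\thick X$. So $\thick X$ lies strictly between the compact objects and $\thick F$, which already answers the question of the introduction.

\section{The Balmer spectrum}

Recall that $\Spc(\cC^{\dual})$ is the space of prime thick tensor-ideals \cite{Balmer05}. We produce many primes by letting the construction alternate between slow and fast growth.

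\begin{theorem}\label{thm:main}
There are objects $X_\Sigma\in\thick F$, for $\Sigma\subseteq\mathbb N$, whose $K(n)$-localizations generate $\mathcal D_{n-1}$ and which have the following property. For every non-principal ultrafilter $\cU$ on $\mathbb N$ there is a prime $\mathcal P_\cU\in\Spc(\cC^{\dual})$ such that
\[
X_\Sigma\in\mathcal P_\cU\iff\Sigma\in\cU.
\]
\end{theorem}

Let $\lambda$ and $\rho$ be as in Theorems \ref{thm:lower} and \ref{thm:construction}. Fix $s\ge3m$ and $\mu$ with $\rho^{1/s}<\mu<\lambda$.

\begin{lemma}\label{lem:large}
Let $Y$ be a finite tensor product of objects $X[\tau]$, with all $\tau$ of the same length $l$. Then $\liminf_j\nu_Y(j)^{1/j}\ge\lambda$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:nu}(2), the inequality is invariant under maps whose fiber is killed by a power of $v$. By Theorem \ref{thm:construction}(3) we may thus replace each factor by $W\otimes Z_b$, where $b=s(l+1)$. The thick subcategory theorem and Lemma \ref{lem:euler}(2) then give $F\otimes Z_b\in\thick Y$. Now use Lemma \ref{lem:nu}(3) and Theorem \ref{thm:lower}.
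\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We construct integers $0=l_0<l_1<\cdots$ and $j_0<j_1<\cdots$, together with initial segments $\tau_\sigma$ of length $l_i$ for the words $\sigma\in\{0,1\}^i$. Suppose that we have reached stage $i$. Let $e$ bound all entries of the $\tau_\sigma$, and put
\[
Y_i=\bigotimes_{\sigma\in\{0,1\}^i}X[\tau_\sigma]^{\otimes i}.
\]
By Lemma \ref{lem:large} we can choose $l=l_{i+1}$ so large that $j_i=sl-s-m$ satisfies
\[
C\rho^l\max(e,l+2)\le\mu^{j_i}\qquad\text{and}\qquad\nu_{Y_i}(j_i-i-m)>2i\mu^{j_i}.
\]
By Lemma \ref{lem:nu}(4) there is $k$ with $\nu_{Y_i\otimes M_k}(j_i-i)>i\mu^{j_i}$. We obtain $\tau_{\sigma1}$ by extending $\tau_\sigma$ with the constant value $\max(e,l+2)$, and $\tau_{\sigma0}$ by extending it with the constant value $\max(e,l+2,2k)$.

The characteristic function of $\Sigma$ now determines an admissible sequence $\be_\Sigma$, and we put $X_\Sigma=F\otimes X(\be_\Sigma)$. Its $K(n)$-localization generates $\mathcal D_{n-1}$ by Proposition \ref{prop:type}. Theorem \ref{thm:construction}(1) gives
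\begin{equation}\label{eq:small}
\nu_{X_\Sigma}(j_i)\le\mu^{j_i}\qquad\text{for }i\in\Sigma.
\end{equation}
Next let $X=X_{\Sigma_1}\otimes\dots\otimes X_{\Sigma_t}$, and suppose that $i\ge t$ lies in none of $\Sigma_1,\dots,\Sigma_t$. Take the integer $k$ chosen at stage $i$. By Theorem \ref{thm:construction}(2), we may replace the factors $X(\be_\Sigma)$ of $X\otimes M_k$, one at a time, by factors $X[\tau_\sigma]$ of $Y_i$. Lemma \ref{lem:nu}(1) then gives
\begin{equation}\label{eq:big}
\nu_X(j_i-i)\ge\nu_{Y_i\otimes M_k}(j_i-i)>i\mu^{j_i}.
\end{equation}

Let $\mathcal I_\cU$ consist of those $Y\in\cC^{\dual}$ for which there is an integer $N$ with
\[
\{i\mid\nu_Y(j_i-N)\le N\mu^{j_i}\}\in\cU.
\]
This is a thick tensor-ideal by Lemma \ref{lem:nu}. By \eqref{eq:small} it contains $X_\Sigma$ for every $\Sigma\in\cU$. By \eqref{eq:big} it contains no finite tensor product of objects $X_\Sigma$ with $\Sigma\notin\cU$, including the empty product. A thick tensor-ideal which is disjoint from a multiplicative class of objects is contained in a prime with the same property \cite[Lemma 2.2]{Balmer05}. This gives $\mathcal P_\cU$.
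\end{proof}

\begin{corollary}\label{cor:main}
Let $n\ge2$ and let $p$ be any prime.
\begin{enumerate}
\item The space $\Spc(\Sp_{T(n)}^{\dual})$ has cardinality $2^{2^{\aleph_0}}$ and is not Noetherian.
\item If $\Sigma'\setminus\Sigma$ is infinite, then $X_\Sigma\notin\thick{X_{\Sigma'}}$.
\item The functor $L_{K(n)}\colon\Sp_{T(n)}^{\dual}\to\Sp_{K(n)}^{\dual}$ does not detect tensor-nilpotence of maps.
\end{enumerate}
\end{corollary}

\begin{proof}
There are $2^{2^{\aleph_0}}$ non-principal ultrafilters on $\mathbb N$, and they give distinct primes. Conversely, the homotopy category of compact objects of $\cC$ is essentially countable, and every dualizable object is a sequential colimit of compact ones. So there are at most $2^{\aleph_0}$ dualizable objects up to equivalence, and at most $2^{2^{\aleph_0}}$ primes. If the spectrum were Noetherian, the closure of each point would be the support of an object \cite[Corollary 2.17]{Balmer05}, leaving room for only $2^{\aleph_0}$ points. This proves (1).

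For (2), choose a non-principal $\cU$ containing $\Sigma'\setminus\Sigma$. Then $\mathcal P_\cU$ contains $X_{\Sigma'}$ but not $X_\Sigma$.

For (3), a functor out of a rigid category which detects tensor-nilpotence induces a surjection on Balmer spectra \cite[Theorem 1.3]{Balmer18}. This is impossible here, since $\Spc(\Sp_{K(n)}^{\dual})$ has $n+1$ points \cite{Ma}.
\end{proof}

\begin{remark}
Each $\mathcal P_\cU$ contains the finite spectra of type $n$ and does not contain $F$. All the new primes thus lie over a single point of the Balmer spectrum of finite spectra. We do not know the fibers over the points of lower height. In particular, we do not know whether a dualizable $T(n)$-local spectrum must generate the unit ideal when its $K(n)$-localization does.
\end{remark}

\begin{thebibliography}{BHLM26}

\bibitem[Bal05]{Balmer05} P.~Balmer, \emph{The spectrum of prime ideals in tensor triangulated categories}, J. Reine Angew. Math. 588 (2005), 149--168.

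\bibitem[Bal18]{Balmer18} P.~Balmer, \emph{On the surjectivity of the map of spectra associated to a tensor-triangulated functor}, Bull. Lond. Math. Soc. 50 (2018), 487--495.

\bibitem[BHN22]{BHN} T.~Barthel, D.~Heard, and N.~Naumann, \emph{On conjectures of Hovey--Strickland and Chai}, Selecta Math. 28 (2022).

\bibitem[Bur22]{Burklund} R.~Burklund, \emph{Multiplicative structures on Moore spectra}, arXiv:2203.14787.

\bibitem[BHLS23]{BHLS} R.~Burklund, J.~Hahn, I.~Levy, and T.~M. Schlank, \emph{$K$-theoretic counterexamples to Ravenel's telescope conjecture}, arXiv:2310.17459.

\bibitem[BHLM26]{BHLM} R.~Burklund, M.~Hausmann, I.~Levy, and L.~Meier, \emph{Periodicity in $G$-spectra}, arXiv:2612.04707.

\bibitem[CSY24]{CSY} S.~Carmeli, T.~M. Schlank, and L.~Yanovski, \emph{Chromatic cyclotomic extensions}, Geom. Topol. 28 (2024).

\bibitem[DHS88]{DHS} E.~S. Devinatz, M.~J. Hopkins, and J.~H. Smith, \emph{Nilpotence and stable homotopy theory I}, Ann. of Math. 128 (1988), 207--241.

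\bibitem[Hah16]{Hahn} J.~Hahn, \emph{On the Bousfield classes of $H_\infty$-ring spectra}, arXiv:1612.04386.

\bibitem[HPS99]{HPS} M.~J. Hopkins, J.~H. Palmieri, and J.~H. Smith, \emph{Vanishing lines in generalized Adams spectral sequences are generic}, Geom. Topol. 3 (1999), 155--165.

\bibitem[HS98]{HS98} M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998), 1--49.

\bibitem[HS99]{HS99} M.~Hovey and N.~P. Strickland, \emph{Morava $K$-theories and localisation}, Mem. Amer. Math. Soc. 139 (1999), no.~666.

\bibitem[Kuh04]{Kuhn} N.~J. Kuhn, \emph{Tate cohomology and periodic localization of polynomial functors}, Invent. Math. 157 (2004), 345--370.

\bibitem[Ma26]{Ma} C.~Ma, \emph{Invariant primes in Lubin--Tate space and Hovey--Strickland at every height}, arXiv:2610.10072.

\bibitem[Mat16]{Mathew} A.~Mathew, \emph{The Galois group of a stable homotopy theory}, Adv. Math. 291 (2016), 403--541.

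\bibitem[Mit86]{Mitchell} S.~A. Mitchell, \emph{A filtration of the loops on $SU(n)$ by Schubert varieties}, Math. Z. 193 (1986), 347--362.

\bibitem[Oka83]{Oka} S.~Oka, \emph{Small ring spectra and $p$-rank of the stable homotopy of spheres}, Contemp. Math. 19 (1983), 267--308.

\bibitem[Ope26]{OAI} OpenAI, \emph{Stabilizer orbits and thick tensor ideals of dualizable $K(n)$-local spectra}, preprint (2026), github.com/openai/math.

\bibitem[Rav92]{Ravenel} D.~C. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Stud. 128, Princeton University Press, 1992.

\bibitem[W\"ur91]{Wurgler} U.~W\"urgler, \emph{Morava $K$-theories: a survey}, Lecture Notes in Math. 1474, Springer, 1991, 111--138.

\end{thebibliography}
\end{document}
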